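\documentclass{amsart}

\usepackage{enumerate}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\mm}{\mathfrak{m}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{PWconj}{The Petersen-Wilhelm Conjecture}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\title{A reverse Petersen-Wilhelm inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C20, 53C21, 55M20, 55N22}

\begin{document}

\begin{abstract}
Petersen and Wilhelm conjectured that the fiber of a Riemannian submersion from a compact positively curved manifold is smaller than the base. This was recently disproved. We show that over symmetric spaces an inequality holds in the opposite direction. If the base is a round $n$-sphere, then a fiber of positive dimension has dimension at least $n/4-O(\log n)$. Over complex and quaternionic projective spaces, the dimension of the fiber is either at most $7$ or bounded below by a fixed multiple of the dimension of the base. No assumption is made on the fibers, the holonomy or the isometry group.
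\end{abstract}

\maketitle

\section{Introduction}

By the Gray-O'Neill formula, positive (sectional) curvature passes from the total space of a Riemannian submersion to its base. Most classical examples of positively curved manifolds are quotients, or fiber over a compact rank one symmetric space. It is therefore a basic problem to understand how positive curvature constrains a submersion, starting with the dimensions involved. For many years the expected answer was the following.

\begin{PWconj}
The fiber $F$ of a Riemannian submersion $M\to B$ from a compact positively curved manifold, with $\dim B>0$, satisfies $\dim F<\dim B$.
\end{PWconj}

The inequality holds if the fibers are totally geodesic. Amann and Kennard \cite{AK} and Gonz\'alez-\'Alvaro and Radeschi \cite{GAR} verified it, by topological methods, for all the positively curved manifolds known in 2017. Gonz\'alez-\'Alvaro and Guijarro \cite{GAG} bounded $\dim F$ from above in terms of the geometry of $B$.

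The situation changed after Brendle and Hung \cite{BH} found a positively curved metric on $\sph^2\times\sph^2$. Each of the following projections is now known to be a Riemannian submersion for some positively curved metric, so the conjecture is false.

\begin{itemize}
\item $\sph^2\times\sph^2\to\sph^2$, by Cavenaghi, Georgiev and Speran\c{c}a \cite{CGS} and by Li and Petersen \cite{LP}.
\item $\sph^2\times\sph^3\to\sph^2$, by Jiang \cite{Ji}, where the fibers are the orbits of a free isometric action.
\item $\sph^2\times\sph^3\to\sph^2$ and $\sph^6\times\sph^7\to\sph^6$ with a \emph{round} base, by Cavenaghi, Georgiev, Li, Petersen and Speran\c{c}a \cite{CGLPS}.
\item The three projections of $\sph^2\times\sph^3\times\sph^2$ onto its factors, by Liu and Xu \cite{LX}.
\end{itemize}

In these examples the fiber is never small compared with the base. The same is true of the Hopf and twistor fibrations over $\sph^2$, $\sph^4$ and $\sph^8$. This suggests the opposite question: how \emph{small} can the fiber be?

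For totally geodesic fibers the question belongs to the theory of fat bundles, where obstructions come from characteristic classes \cite{We,DR,FZ}. Those arguments do not apply to general submersions, as the product bundles above show. The closest general result that we know is \cite[Theorem 1.6]{CGLPS}: the nontrivial $\sph^2$-bundle over a round $\sph^2$ has no positively curved submersion metric. We are not aware of any general lower bound for $\dim F$, or even of a result excluding $\sph^n\times\sph^2\to\sph^n$ over a round sphere of large dimension. We prove that over symmetric spaces there is a lower bound which is linear in $\dim B$.

\begin{maintheorem}\label{T:sphere}
Let $M\to\sph^n$ be a Riemannian submersion from a compact positively curved manifold onto a round sphere, with fiber $F$ of positive dimension. Then
\[
n\leq 8\dim F+33\qquad\text{and}\qquad n\leq 4\dim F+22\log_2 n+3.
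\]
\end{maintheorem}

Over $\CP^n$ and $\HP^n$ the Hopf fibrations have fibers of bounded dimension, and the statement takes the form of a gap theorem.

\begin{maintheorem}\label{T:projective}
Let $M\to B$ be a Riemannian submersion from a compact positively curved manifold onto $\CP^n$ or $\HP^n$ with its Fubini-Study metric, with fiber $F$. Then either $\dim F\leq 7$ or $\dim B\leq 16\dim F+92$.
\end{maintheorem}

Together, the two theorems cover every locally symmetric base.

\begin{maincorollary}\label{C:symmetric}
The fiber $F$ of a Riemannian submersion from a compact positively curved manifold onto a locally symmetric space $B$ satisfies $\dim F\leq 7$ or $\dim B<28\dim F$.
\end{maincorollary}

In particular, a given manifold of positive dimension is the fiber of a positively curved submersion onto only finitely many round spheres. The theorems apply to trivial bundles, so they cannot be detected by topological restrictions on fibrations such as those in \cite{AK,GAR}. They also allow noncompact holonomy groups, which do occur in the examples over round spheres \cite[Theorem 1.5]{CGLPS}. The proofs use only the curvature of planes that contain a horizontal vector.

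We do not expect the constants to be optimal. The Hopf fibrations show that the number $7$ in Theorem \ref{T:projective} cannot be lowered below $1$ for $\CP^n$, or below $3$ for $\HP^n$. The symmetric metric on the base is used in an essential way, and we do not know whether a similar inequality holds for arbitrary base metrics.

Both theorems are proved by the same strategy. Along a horizontal geodesic, positive curvature gives a differential inequality for the dual holonomy fields of Speran\c{c}a \cite{Sp}. It is a version, for arbitrary submersions, of the inequalities found for connection metrics and souls by Chaves, Derdzinski and Rigas \cite{CDR} and Tapp \cite{Ta}. If such a field closes up over a great circle, then Wirtinger's inequality forces certain Fourier coefficients of the O'Neill tensor to be nonzero. Closed horizontal lifts of great circles also appear in \cite[Theorem 1.6]{CGLPS}. We express the closing of the field and the vanishing of these coefficients as a system of equivariant equations on a product of spheres, and we show that the system has a solution when the fiber is small.

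The Stiefel-Whitney classes of this system vanish when $\dim B$ is just below a power of $2$, so we work in complex cobordism. This step is modeled on the nonimmersion theorems for real projective spaces of Astey \cite{As} and Davis \cite{Da}. We carry out the computation in Drinfeld's rings of level structures \cite{Dr}.

Section \ref{S:prelim} contains the geometric and algebraic tools. Spheres are treated in Section \ref{S:sphere}, and projective spaces in Section \ref{S:projective}.

\section{Basics on holonomy and complex cobordism}\label{S:prelim}

Throughout, $\pi:M\to B$ is a Riemannian submersion from a compact positively curved manifold, and $N>0$ is the dimension of its fibers. We identify vertical vectors with covectors of the fibers by means of the metric.

\subsection{Dual holonomy fields}
The horizontal lifts of a piecewise smooth path in $B$ define a diffeomorphism between the fibers over its endpoints. We call the induced diffeomorphism of their cotangent bundles the \emph{transport} along the path. It is linear on each cotangent space.

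Let $c$ be a horizontal unit speed geodesic and let $X=\dot c$. For a horizontal or a vertical field along $c$, a prime denotes the covariant derivative followed by projection to the same subbundle. On horizontal fields this is the covariant derivative of $B$. For $Y$ horizontal and $V$ vertical we have
\[
\nabla_XY=Y'+AY,\qquad \nabla_XV=V'-A^*V,
\]
where $A=A_X$ is the O'Neill tensor and $AX=0$. Let $S$ be the shape operator of the fibers, defined by $SV=(\nabla_VX)^{\mathrm{vert}}$ with $X$ extended as a basic field. It is symmetric.

Varying $c$ through horizontal lifts of $\pi\circ c$ gives the \emph{holonomy fields}. These are the vertical solutions of $J'=SJ$, and they are Jacobi fields (see \cite[Chapter 1]{GW}). Transport of a covector along $\pi\circ c$ gives a \emph{dual holonomy field}, that is, a vertical solution of $\nu'=-S\nu$.

\begin{proposition}\label{P:inequality}
Let $\nu$ be a nonzero dual holonomy field along $c$, and put $u=A^*\nu$. Let $R_B$ be the Jacobi operator of $B$ along $\pi\circ c$, acting on horizontal vectors orthogonal to $X$. Then
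\begin{equation}\label{E:inequality}
|u|^2-\langle R_B^{-1}u',u'\rangle+\tfrac12\big(|\nu|^2\big)''>0.
\end{equation}
\end{proposition}

\begin{proof}
Let $R$ be the Jacobi operator of $M$ along $c$. A holonomy field satisfies $\nabla_XJ=SJ-A^*J$. Differentiating again and using the Jacobi equation gives
\[
RJ=(AA^*-S'-S^2)J+\big((A^*)'+2A^*S\big)J.
\]
Every vertical vector is a value of a holonomy field, so we may replace $J$ by $\nu$ in this formula. From $\nu'=-S\nu$ we obtain
\[
u'=(A^*)'\nu-A^*S\nu,\qquad \tfrac12\big(|\nu|^2\big)''=-\langle S'\nu,\nu\rangle+2|S\nu|^2.
\]
Hence, for horizontal $Y\perp X$,
\[
\langle R\nu,\nu\rangle=|u|^2+\tfrac12\big(|\nu|^2\big)''-3|S\nu|^2,\qquad
\langle R\nu,Y\rangle=\langle u',Y\rangle+3\langle S\nu,AY\rangle.
\]
The Gray-O'Neill formula reads $\langle RY,Y\rangle=\langle R_BY,Y\rangle-3|AY|^2$. In particular $R_B$ is positive definite. Adding these identities, we find
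\[
\langle R(Y+\nu),Y+\nu\rangle=\langle R_BY,Y\rangle+2\langle u',Y\rangle+|u|^2+\tfrac12\big(|\nu|^2\big)''-3|AY-S\nu|^2.
\]
The left side is positive, because $Y+\nu$ is nonzero and orthogonal to $X$. Since $u$ and $u'$ are orthogonal to $X$, we may take $Y=-R_B^{-1}u'$, and \eqref{E:inequality} follows.
\end{proof}

\subsection{Fields over great circles}\label{SS:circles}
Let $\KK$ be $\RR$, $\CC$ or $\HH$, and let $d=\dim_\RR\KK$. In this subsection $B$ is $\sph^n$, $\CP^n$ or $\HP^n$ respectively, with $n\geq2$. Let $\sigma$ be the map from the unit sphere of $\KK^{n+1}$ to $B$ given by the identity if $\KK=\RR$, and by the Hopf map otherwise. We scale the metrics so that $\sigma$ is a Riemannian submersion. Fix a unit vector $e\in\KK^{n+1}$, write $\KK^n$ for its $\KK$-orthogonal complement, and let $F$ be the fiber of $\pi$ over $\sigma(e)$. Set
\[
W=\{(p,q)\in\sph^{dn-1}\times\sph^{dn-1} : \langle p,q\rangle_\KK=0\}\subset\KK^n\times\KK^n.
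\]

For $\KK$-orthogonal unit vectors $p$ and $q$, the great circle $\gamma(\theta)=p\cos\theta+q\sin\theta$ is horizontal for $\sigma$, so $\sigma\circ\gamma$ is a geodesic. Denote by $\tau_{pq}$ the transport along $\sigma\circ\gamma|_{[0,\pi/2]}$. For $(p,q)\in W$ and $\nu\in T^*F$, transport around the triangle with vertices $e,p,q$ defines
\[
\phi(p,q,\nu)=\tau_{qe}\,\tau_{pq}\,\tau_{ep}\,\nu\ \in T^*F.
\]

We associate to $(p,q,\nu)$ a field $\nu(\theta)$ over $\sigma\circ\gamma$, with $\theta\in\RR/2\pi\ZZ$. On the half circle centered at $0$, it is the dual holonomy field with $\nu(0)=\tau_{ep}\nu$. On the half circle centered at $\pi$, it is the one with $\nu(\pi)=\tau_{e,-p}\,\nu$. The two halves agree at $\theta=\pm\pi/2$, foot points included, exactly when
\begin{equation}\label{E:closing}
\phi(p,q,\nu)=\phi(-p,q,\nu),\qquad \phi(p,-q,\nu)=\phi(-p,-q,\nu).
\end{equation}

Whether or not \eqref{E:closing} holds, we can form $u=A^*\nu(\theta)$ on each half, project it to $B$, and lift it $\sigma$-horizontally along $\gamma$. The lift decomposes as
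\[
u_0+\dot\gamma\,u_1,\qquad u_0(\theta)\in\{p,q\}^{\perp_\KK}\subset\KK^{n+1},\quad u_1(\theta)\in\operatorname{Im}\KK,
\]
where scalars act on the right. Integrating over $\RR/2\pi\ZZ$, we define
\[
I=\int u_0\,d\theta,\qquad I_0=\int u_1\,d\theta,\qquad I_1=\int u_1\cos\theta\,d\theta,\qquad I_2=\int u_1\sin\theta\,d\theta.
\]
If $\KK=\RR$, then $u_1=0$ and only $I$ is relevant.

\begin{proposition}\label{P:equations}
The maps $I,I_0,I_1,I_2$ are continuous on $W\times T^*F$ and linear on each cotangent space of $F$. Moreover:
\begin{enumerate}[a.]
\item $I$ is odd in $p$ and in $q$; $I_0$ is even in $p$ and in $q$; $I_1$ is odd in $p$ and even in $q$; and $I_2$ is even in $p$ and odd in $q$.
\item If $\nu\neq0$ and \eqref{E:closing} holds, then $I,I_0,I_1,I_2$ do not all vanish at $(p,q,\nu)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Continuity and linearity follow from the definition of transport.

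a. Replacing $p$ by $-p$ reparametrizes both $\gamma$ and the field $\nu(\theta)$ by $\theta\mapsto\pi-\theta$. Replacing $q$ by $-q$ reparametrizes them by $\theta\mapsto-\theta$. In each case the velocity changes sign, and so does $u$. Thus, apart from the reparametrization, $u_0$ changes sign and $u_1$ does not. This gives the stated parities.

b. By \eqref{E:closing}, the foot points of $\nu(\theta)$ trace out a closed horizontal lift of $\sigma\circ\gamma$, and $\nu(\theta)$ is a smooth $2\pi$-periodic dual holonomy field along it. The fields $u_0+\dot\gamma u_1$ with $u_0$ and $u_1$ constant project to parallel fields in $B$. The operator $R_B$ acts by $1$ on the first summand and by $4$ on the second. Integrating \eqref{E:inequality} therefore gives
\[
\int\Big(|u_0|^2-|u_0'|^2+|u_1|^2-\tfrac14|u_1'|^2\Big)\,d\theta>0.
\]
If the four integrals vanished, the Fourier series of $u_0$ would contain only frequencies $\geq1$, and that of $u_1$ only frequencies $\geq2$. The left side would then be nonpositive.
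\end{proof}

\subsection{Euler classes}
We use the following standard facts about complex cobordism $MU^*$ (see \cite[Part II]{Ad}). Complex vector bundles have Thom classes, Euler classes and Gysin sequences. The coefficient ring, also written $MU^*$, is torsion free and concentrated in even degrees, and $MU^*(X\times\CP^{m-1})=MU^*(X)[x]/(x^m)$. The Euler class of a tensor product of line bundles with Euler classes $x$ and $y$ is a formal group law, which we write as $x\boxplus y$. By Quillen's theorem, it is the universal formal group law. We put $[2](x)=x\boxplus x$.

On a product of two or three real projective spaces, let $L_i$ be the complexified tautological line bundle of the $i$-th factor. Write $x,y,t$ for the Euler classes of $L_1,L_2,L_3$. Sections of $L_1$ correspond to complex functions on the product of spheres that are odd in the first variable and even in the others. Sections of tensor products such as $L_1L_2$ are described in the same way.

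\begin{lemma}\label{L:kernel}
Let $f$ be a homogeneous power series with coefficients in $MU^*$.
\begin{enumerate}[a.]
\item If $f(x,y)=0$ in $MU^*(\RP^{2m-1}\times\RP^{2m-1})$, then $f$ lies in the ideal generated by $x^m$, $y^m$, $[2](x)$ and $[2](y)$.
\item If $f(x,y,t)=0$ in $MU^*(\RP^{2m+1}\times\RP^{2m+1}\times\RP^7)$, then $f$ lies in the ideal generated by $x^m$, $y^m$, $t^4$, $[2](x)$, $[2](y)$ and $[2](t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\RP^{2m-1}\to\CP^{m-1}$ is the circle bundle of the square of the tautological line bundle. Its Euler class is $[2](x)$. Put
\[
X_m=\RP^{2m-1}\times\RP^{2m-1},\quad X'_m=\RP^{2m-1}\times\CP^{m-1},\quad \Lambda_m=MU^*[x,y]/(x^m,y^m).
\]
The Gysin sequence of $X'_m\to\CP^{m-1}\times\CP^{m-1}$ identifies $MU^{\mathrm{even}}(X'_m)$ with $\Lambda_m/([2](x))$. It identifies $MU^{\mathrm{odd}}(X'_m)$ with the annihilator of $[2](x)$ in $\Lambda_m$.

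a. By the Gysin sequence of $X_m\to X'_m$, an even class on $X'_m$ vanishes on $X_m$ if and only if it is $[2](y)$ times an even class. The claim follows.

b. The series $[2](x)/x$ has constant term $2$, so it is not a zero divisor in the torsion free ring $\Lambda_{m+1}$. The annihilator of $[2](x)$ in $\Lambda_{m+1}$ is therefore $x^m\Lambda_{m+1}$. Hence every odd class on $X'_{m+1}$ restricts to zero on $X'_m$. By naturality of the Gysin sequence, every even class on $X_{m+1}$ restricts on $X_m$ to a class pulled back from $X'_m$, that is, to a polynomial in $x$ and $y$.

The Gysin sequence for the factor $\RP^7$ now gives $f=[2](t)\,g$ in the ring $MU^*(X_{m+1})[t]/(t^4)$, where $g$ has even coefficients. After restriction to $X_m$ we may replace $g$ by a polynomial in $x,y,t$. It remains to apply part a to the coefficient of each power of $t$ in $f-[2](t)\,g$.
\end{proof}

\subsection{Level structures}\label{SS:level}
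We use the following consequence of \cite[Proposition 4.3]{Dr}, applied to a formal group of height $h$ over $\overline{\mathbb F}_2$. There is a complete regular local ring $(D_h,\mm)$ of dimension $h$, with residue field $\overline{\mathbb F}_2$, a formal group law $\boxplus$ over $D_h$, and a homomorphism $\lambda:(\ZZ/2)^h\to(\mm,\boxplus)$, with two properties:
\begin{itemize}
\item $\lambda$ maps the standard basis to a regular system of parameters;
\item $[2](T)$ is a unit multiple of $\prod_a(T-\lambda(a))$ in $D_h[[T]]$.
\end{itemize}
We call the parameters $x,y$ if $h=2$, and $x,y,t$ if $h=3$. Quillen's theorem gives a ring homomorphism $MU^*\to D_h$ carrying one formal group law to the other. Power series in the Euler classes can thus be evaluated in $D_h$, and $[2](x)$, $[2](y)$, $[2](t)$ evaluate to zero.

Write $\doteq$ for equality up to a unit, and put $z=x\boxplus y$. Each point $w_2$ in the image of $\lambda$ is its own inverse, so $w_1\boxplus w_2\doteq w_1-w_2$ for all $w_1\in\mm$. In particular $z\doteq x-y$. Also $z\equiv x$ modulo $y$. Comparing the coefficients of $T$ in the formula for $[2](T)$ gives
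\begin{equation}\label{E:two}
2\doteq xyz\quad\text{in }D_2,\qquad\qquad 2\doteq t\,(xyz)^2\quad\text{in }D_3/(t^2).
\end{equation}

Let $v$ denote the $2$-adic valuation. By Kummer's theorem, $v\binom rj$ is the number of carries when $j$ and $r-j$ are added in base $2$. Therefore $v\binom rj\leq\log_2r$, and
\begin{equation}\label{E:Kummer}
v\binom rj\leq1\qquad\text{if $j$ is a power of $2$ and $j<r<3j$.}
\end{equation}

\begin{lemma}\label{L:algebra}
Let $b$ be a power of $2$, let $0<j<r$ be multiples of $b$, and put $s=v\binom rj$. Let $\alpha,\beta\geq0$ be integers.
\begin{enumerate}[a.]
\item If $2s<b$, $j\leq m-1-s$ and $\alpha+r-j\leq m-1-2s$, then $x^\alpha(x-y)^r$ does not lie in the ideal $(x^m,y^m)$ of $D_2$.
\item If $s\leq1$, $b\geq8$, $\beta+j\leq m-3$ and $\alpha+r-j\leq m-5$, then $x^\alpha y^\beta(x-y)^r$ does not lie in the ideal $(x^m,y^m,t^2)$ of $D_3$.
\end{enumerate}
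\end{lemma}

\begin{proof}
For $0<i<b$ we have
\[
\binom r{j+i}=\binom rj\,\frac{r-j}{j+i}\,\prod_{l=1}^{i-1}\frac{r-j-l}{j+l}.
\]
The factors in the last product have valuation zero, and $v(r-j)>v(i)=v(j+i)$. The same argument applies with $r-j$ in place of $j$. Hence
\begin{equation}\label{E:neighbors}
2^{s+1}\ \text{ divides }\ \binom r{j+i}\qquad\text{for }0<|i|<b.
\end{equation}
We will also use that the parameters form a regular sequence. It follows that $x^{m-1}y^{m-1}\notin(x^m,y^m)$ in $D_2$, and that $t\,x^{m-1}y^{m-1}\notin(x^m,y^m,t^2)$ in $D_3$.

a. The hypotheses allow us to multiply $x^\alpha(x-y)^r$ by a monomial so as to obtain
\[
\sum_i\pm\binom r{j+i}\,x^{m-1-2s-i}\,y^{m-1-s+i}.
\]
The $i$-th term lies in $(x^m,y^m)$ unless $-2s\leq i\leq s$. Consider a nonzero $i$ in this range. By \eqref{E:two} and \eqref{E:neighbors} the coefficient lies in $\mm^{3s+3}$, so the term lies in $\mm^{2m+1}\subset(x^m,y^m)$. By \eqref{E:two} again, the term with $i=0$ is a unit multiple of
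\[
x^{m-1-s}y^{m-1}z^s\equiv x^{m-1}y^{m-1}\pmod{y^m}.
\]
Thus the sum does not lie in $(x^m,y^m)$.

b. This time we multiply by a monomial so as to obtain
\[
\sum_i\pm\binom r{j+i}\,x^{m-1-4s-i}\,y^{m-1-2s+i}.
\]
Only the terms with $-4s\leq i\leq2s$ can lie outside $(x^m,y^m,t^2)$. If $s=0$, what remains is a unit multiple of $x^{m-1}y^{m-1}$, which is not in this ideal. Suppose that $s=1$. By \eqref{E:neighbors}, the remaining terms with $i\neq0$ are divisible by $4$, and $4\in(t^2)$ by \eqref{E:two}. Modulo $t^2$, the term with $i=0$ is a unit multiple of $t\,x^{m-3}y^{m-1}z^2$. This is congruent to $t\,x^{m-1}y^{m-1}$ modulo $y^m$, so it is not in the ideal either.
\end{proof}

\section{Submersions onto spheres}\label{S:sphere}

We deduce Theorem \ref{T:sphere} from Proposition \ref{P:equations} and the following statement of Borsuk-Ulam type.

\begin{proposition}\label{P:BU2}
Let $Z$ be an almost complex manifold of real dimension $2N$, and let $X=\sph^{2m-1}\times\sph^{2m-1}$. Let $\phi:X\to Z$ be null-homotopic, and let $\Theta:X\to\CC^{m+2}$ be continuous and odd in each variable. Put $\ell=\lfloor\log_2(2m)\rfloor$, and suppose that
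\[
m\geq4N+17\qquad\text{or}\qquad m\geq2N+11\ell+2.
\]
Then there is a point $(p,q)\in X$ with
\[
\Theta(p,q)=0,\qquad\phi(p,q)=\phi(-p,q),\qquad\phi(p,-q)=\phi(-p,-q).
\]
\end{proposition}

\begin{proof}
The group $\Gamma=\ZZ/2\times\ZZ/2$ acts freely on $X$ by changing the signs of $p$ and $q$, with quotient $\bar X=\RP^{2m-1}\times\RP^{2m-1}$. Let its two generators send $(z_1,z_2,z_3,z_4)\in Z^4$ to $(z_2,z_1,z_4,z_3)$ and to $(z_3,z_4,z_1,z_2)$. The map
\[
(p,q)\longmapsto\big(\phi(p,q),\,\phi(-p,q),\,\phi(p,-q),\,\phi(-p,-q)\big)
\]
is then equivariant. It defines a section $\Phi$ of the bundle $E=(X\times Z^4)/\Gamma\to\bar X$.

The equations $z_1=z_2$ and $z_3=z_4$ define a $\Gamma$-invariant almost complex submanifold of $Z^4$. Hence they define a closed submanifold $\Delta\subset E$ with complex normal bundle of rank $2N$. Let $U\in MU^{4N}(E)$ be the image of its Thom class. The class $\Phi^*U$ restricts to zero on the open set where $\Phi$ misses $\Delta$.

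A null-homotopy of $\phi$ deforms $\Phi$ to the section given by a point $(z_0,z_0,z_0,z_0)$. This section lies in $\Delta$. Along it, the normal bundle of $\Delta$ is associated with the part of $(T_{z_0}Z)^4$ on which the first generator acts by $-1$, so it is $\CC^N\otimes(L_1\oplus L_1L_2)$. Therefore
\[
\Phi^*U=x^N(x\boxplus y)^N.
\]
Similarly, $\Theta$ is a section of $\CC^{m+2}\otimes L_1L_2$. The Euler class $(x\boxplus y)^{m+2}$ of this bundle restricts to zero on the open set where $\Theta\neq0$.

Suppose that the desired point does not exist. Then the two open sets cover $\bar X$, and the product of the two classes vanishes. By Lemma \ref{L:kernel} and Section \ref{SS:level},
\begin{equation}\label{E:relation}
x^N(x-y)^r\in(x^m,y^m)\subset D_2\qquad\text{for all }r\geq N+m+2.
\end{equation}
In each of the two cases we choose $b$, $r$ and $j$ so that \eqref{E:relation} contradicts Lemma \ref{L:algebra}.a with $\alpha=N$. In both cases $r$ is the least multiple of $b$ that is at least $N+m+2$, so that $r\leq N+m+1+b$.

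Suppose first that $m\geq4N+17$. Take $b=4$, and let $j$ be the largest power of $2$ with $j\leq m-2$. Then $2j\geq m-1$, so $j\geq2N+8$ and $j<r\leq N+2j+6<3j$. By \eqref{E:Kummer} we have $s\leq1$. Finally,
\[
N+r-j\leq2N+m+5-j\leq m-3.
\]
Thus the hypotheses of the lemma hold.

Suppose now that $m\geq2N+11\ell+2$. Let $b$ be the power of $2$ with $2\ell<b\leq4\ell$, and let $j$ be the largest multiple of $b$ with $j\leq m-1-\ell$. Then $j\geq m-\ell-b>0$. Since $r\leq2m$, we have $s\leq\ell$. Finally,
\[
N+r-j\leq2N+1+2b+\ell\leq2N+1+9\ell\leq m-1-2\ell.
\]
Again the hypotheses of the lemma hold.
\end{proof}

\subsection*{Proof of Theorem \ref{T:sphere}}
We may assume that $n\geq2$. We use Section \ref{SS:circles} with $\KK=\RR$. Fix a nonzero $\nu\in T^*F$, and regard $\phi$ and $I$ as maps on $W\subset\sph^{n-1}\times\sph^{n-1}$. The manifold $Z=T^*F$ is symplectic, hence almost complex, and it has real dimension $2N$.

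The triangles with vertices $e,p,q$ lie in the closed hemisphere centered at $e$. Shrinking them radially to $e$, and transporting $\nu$ around the shrunken loops, gives a homotopy from $\phi:W\to Z$ to the constant map $\nu$. Since $W$ is a closed submanifold, the homotopy extension property extends $\phi$ to a null-homotopic map on $\sph^{n-1}\times\sph^{n-1}$.

By Proposition \ref{P:equations}.a, the map $I:W\to\RR^{n+1}$ is odd in each variable. We extend it to $\sph^{n-1}\times\sph^{n-1}$, keeping this property, by Tietze's theorem and averaging. Put $m=\lfloor n/2\rfloor$ and
\[
\Theta(p,q)=\big(\langle p,q\rangle,\,I(p,q)\big)\in\RR^{n+2}\subset\CC^{m+2}.
\]
Restrict $\phi$ and $\Theta$ to $\sph^{2m-1}\times\sph^{2m-1}$. A point as in Proposition \ref{P:BU2} would lie in $W$, satisfy \eqref{E:closing}, and have $I=0$. This is impossible by Proposition \ref{P:equations}.b. Therefore $m\leq4N+16$ and $m\leq2N+11\ell+1$. The theorem follows, since $n\leq2m+1$ and $\ell\leq\log_2n$. \qed

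\section{Submersions onto projective spaces}\label{S:projective}

For Theorem \ref{T:projective} we must also solve the equation $I_0=0$. It is even in both $p$ and $q$, and for the Hopf circle bundle it has no solution. We therefore let $\nu$ vary in a sphere, and use that $I_0$ is odd in $\nu$. The required topological statement has three variables.

\begin{proposition}\label{P:BU3}
If $m\geq8N+46$, then every section of the bundle
\begin{align*}
\xi={}&\CC^N\otimes(L_1\oplus L_1L_2\oplus L_1L_3\oplus L_1L_2L_3)\\
&\oplus\CC^2\otimes(L_1L_2\oplus L_3\oplus L_1L_3\oplus L_2L_3)\ \oplus\ \CC^{m+3}\otimes L_1L_2L_3
\end{align*}
over $\RP^{2m+1}\times\RP^{2m+1}\times\RP^7$ has a zero.
\end{proposition}

\begin{proof}
Otherwise the Euler class of $\xi$ vanishes. By Lemma \ref{L:kernel}.b, the element
\[
t^2\,x^N z^{N+2}\,(x\boxplus t)^{N+2}\,(y\boxplus t)^2\,(z\boxplus t)^{N+m+3}
\]
of $D_3$ then lies in $(x^m,y^m,t^4)$. Since $t$ is not a zero divisor modulo $(x^m,y^m)$, we may cancel $t^2$ and work modulo $(x^m,y^m,t^2)$.

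For $w\in\{x,y,z\}$ we have $(w\boxplus t)^2\doteq(w-t)^2$. This is congruent to $w^2$ modulo $t^2$, because $t$ divides $2$. After raising the exponents of $x\boxplus t$ and $z\boxplus t$ to even integers, we conclude that
\[
x^{2N+3}\,y^2\,(x-y)^r\in(x^m,y^m,t^2)\qquad\text{for all }r\geq2N+m+6.
\]

Let $r$ be the least multiple of $8$ in this range, so that $r\leq2N+m+13$. Let $j$ be the largest power of $2$ with $j\leq m-5$. Then $2j\geq m-4$, so $j\geq4N+21$ and $j<r\leq2N+2j+17<3j$. By \eqref{E:Kummer} we have $v\binom rj\leq1$. Moreover,
\[
2+j\leq m-3,\qquad 2N+3+r-j\leq4N+m+16-j\leq m-5.
\]
This contradicts Lemma \ref{L:algebra}.b with $b=8$, $\alpha=2N+3$ and $\beta=2$.
\end{proof}

\subsection*{Proof of Theorem \ref{T:projective}}
We may assume that $n\geq2$ and $N\geq8$. We use Section \ref{SS:circles} with $\KK=\CC$ or $\HH$, and write $\dim B=dn=2m+2$. Fix a point of $F$, and let $\nu$ range over the unit sphere $\sph^7$ of an $8$-dimensional subspace of the cotangent space at that point.

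By Whitney's theorem $F$ embeds in $\RR^{2N}=\CC^N$. This gives an embedding $T^*F\cong TF\subset\CC^N\times\CC^N$ that is linear on the fibers. On $W\times\sph^7$ define
\[
\delta_\pm(p,q,\nu)=\phi(p,\pm q,\nu)-\phi(-p,\pm q,\nu)\in\CC^N\times\CC^N.
\]
Condition \eqref{E:closing} is equivalent to the vanishing of both $\delta_++\delta_-$ and $\delta_+-\delta_-$. These two maps are odd in $p$, and they are even and odd in $q$ respectively. Their first components record foot points and do not depend on $\nu$. Their second components are odd in $\nu$.

Together with Proposition \ref{P:equations}.a, this shows that the following maps have the parities of sections of the indicated bundles. We use the inclusions $\operatorname{Im}\KK\subset\KK\subset\CC^2$ and $\KK^{n+1}\subset\CC^{m+3}$ of real vector spaces.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{|c|c|}\hline
\text{Map}&\text{Bundle}\\\hline\hline
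\delta_++\delta_-&\CC^N\otimes(L_1\oplus L_1L_3)\\
\delta_+-\delta_-&\CC^N\otimes(L_1L_2\oplus L_1L_2L_3)\\
\langle p,q\rangle_\KK&\CC^2\otimes L_1L_2\\
(I_0,I_1,I_2)&\CC^2\otimes(L_3\oplus L_1L_3\oplus L_2L_3)\\
I&\CC^{m+3}\otimes L_1L_2L_3\\\hline
\end{array}
\]
The map $\langle p,q\rangle_\KK$ is defined on all of $\sph^{2m+1}\times\sph^{2m+1}\times\sph^7$, and its zero set is $W\times\sph^7$. We extend the other maps from this closed set, preserving their parities, by Tietze's theorem and averaging. The result is a section of $\xi$. By Proposition \ref{P:equations}.b it has no zero. Proposition \ref{P:BU3} now gives $m\leq8N+45$, that is, $\dim B\leq16N+92$. \qed

\subsection*{Proof of Corollary \ref{C:symmetric}}
Assume that $N\geq8$ and $\dim B\geq2$. The base is positively curved by the Gray-O'Neill formula, so its universal cover is a compact rank one symmetric space. Pulling the submersion back to this finite cover, we may assume that $B$ is simply connected. If $B$ is the Cayley plane, then $\dim B=16<28N$. In the other cases Theorems \ref{T:sphere} and \ref{T:projective} give $\dim B\leq16N+92<28N$. \qed

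\begin{thebibliography}{10}

\bibitem{Ad} J. F. Adams, \emph{Stable homotopy and generalised homology}, University of Chicago Press, 1974.

\bibitem{AK} M. Amann, L. Kennard, \emph{Positive curvature and rational ellipticity}, Algebr. Geom. Topol. {\bf 15} (2015), 2269--2301.

\bibitem{As} L. Astey, \emph{Geometric dimension of bundles over real projective spaces}, Quart. J. Math. Oxford {\bf 31} (1980), 139--155.

\bibitem{BH} S. Brendle, P. K. Hung, \emph{A metric on $S^2\times S^2$ with positive sectional curvature}, arXiv:2608.19068.

\bibitem{CGLPS} L. F. Cavenaghi, B. Georgiev, X. Li, P. Petersen, L. D. Speran\c{c}a, \emph{Positive sectional curvature on $S^6\times S^7$ with a Riemannian submersion onto the round $S^6$}, arXiv:2612.27702.

\bibitem{CGS} L. F. Cavenaghi, B. Georgiev, L. D. Speran\c{c}a, \emph{Positively curved submersion metrics on $S^2\times S^2$ through Cheeger deformations}, arXiv:2612.00352.

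\bibitem{CDR} L. M. Chaves, A. Derdzinski, A. Rigas, \emph{A condition for positivity of curvature}, Bol. Soc. Brasil. Mat. {\bf 23} (1992), 153--165.

\bibitem{Da} D. M. Davis, \emph{A strong nonimmersion theorem for real projective spaces}, Ann. of Math. {\bf 120} (1984), 517--528.

\bibitem{DR} A. Derdzinski, A. Rigas, \emph{Unflat connections in 3-sphere bundles over $S^4$}, Trans. Amer. Math. Soc. {\bf 265} (1981), 485--493.

\bibitem{Dr} V. G. Drinfeld, \emph{Elliptic modules}, Math. USSR-Sb. {\bf 23} (1974), 561--592.

\bibitem{FZ} L. Florit, W. Ziller, \emph{Topological obstructions to fatness}, Geom. Topol. {\bf 15} (2011), 891--925.

\bibitem{GAG} D. Gonz\'alez-\'Alvaro, L. Guijarro, \emph{Soft restrictions on positively curved Riemannian submersions}, J. Geom. Anal. {\bf 26} (2016), 1442--1452.

\bibitem{GAR} D. Gonz\'alez-\'Alvaro, M. Radeschi, \emph{A note on the Petersen-Wilhelm conjecture}, arXiv:1706.00366.

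\bibitem{GW} D. Gromoll, G. Walschap, \emph{Metric foliations and curvature}, Progress in Mathematics {\bf 268}, Birkh\"auser, 2009.

\bibitem{Ji} X. Jiang, \emph{Positive sectional curvature on $S^2\times S^3$ with full isometry group $\mathrm{Sp}(1)$}, arXiv:2612.24891.

\bibitem{LP} X. Li, P. Petersen, \emph{Positive sectional curvature on $S^2\times S^2$ with a prescribed submersion}, arXiv:2612.08424.

\bibitem{LX} K. Liu, H. Xu, \emph{Positive sectional curvature on $S^2\times S^3\times S^2$}, arXiv:2612.19579.

\bibitem{Sp} L. D. Speran\c{c}a, \emph{On Riemannian foliations over positively curved manifolds}, J. Geom. Anal. {\bf 28} (2018), 2206--2224.

\bibitem{Ta} K. Tapp, \emph{Conditions for nonnegative curvature on vector bundles and sphere bundles}, Duke Math. J. {\bf 116} (2003), 77--101.

\bibitem{We} A. Weinstein, \emph{Fat bundles and symplectic manifolds}, Adv. Math. {\bf 37} (1980), 239--250.

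\end{thebibliography}

\end{document}
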